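\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem*{nota*}{Notation}

\DeclareMathOperator{\cn}{div}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dx}{\dd x}
\newcommand{\dy}{\dd y}
\newcommand{\dz}{\dd z}
\newcommand{\dt}{\dd t}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\xR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nxy}{\nabla_{x,y}}
\newcommand{\nxz}{\nabla_{x,z}}
\newcommand{\tphi}{\widetilde{\phi}}
\newcommand{\Br}{\mathcal{B}}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\Hr}{\mathcal{H}}
\newcommand{\Lr}{\mathcal{L}}
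\newcommand{\Mr}{\mathcal{M}}
\newcommand{\Pm}{\mathcal{P}}
\newcommand{\Qr}{\mathcal{Q}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Sr}{\mathcal{S}}
\newcommand{\Vr}{\mathcal{V}}
\numberwithin{equation}{section}

\title{Local energy decay for water waves of large amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the local energy of three-dimensional water waves decays
polynomially, on average in time, as long as the inclination of the free
surface is bounded by an angle less than $30^\circ$ and the troughs keep a
prescribed distance from the bottom. The energy, the velocity and the
curvature may be large, and the depth and the surface tension are arbitrary.
For two-dimensional waves we obtain a global in time Morawetz inequality up
to the angle $\arcsin(2/3)$. In particular, in these ranges there is no
nontrivial time-periodic solution of finite energy.
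\end{abstract}

\maketitle

\section{Introduction}

Let $d\in\{1,2\}$ and $h\in(0,+\infty]$. We study the irrotational motion of
an ideal fluid which fills, at time $t$, the $(d+1)$-dimensional region
\[
\Omega(t)=\{(x,y)\in\xR^d\times\xR\,:\,-h<y<\eta(t,x)\}.
\]
We write $\nabla=\nabla_x$ and $\nxy=(\nabla,\partial_y)$. The velocity is
$\nxy\phi$, where
\begin{equation}\label{Euler}
\begin{aligned}
&\Delta_{x,y}\phi=0&&\text{in }\Omega(t),\\
&\phi_y=0&&\text{on }y=-h\quad(\text{if }h<\infty),\\
&\partial_t\eta=\phi_y-\nabla\eta\cdot\nabla\phi&&\text{on }y=\eta,\\
&\partial_t\phi+\tfrac12|\nxy\phi|^2+g\eta=\kappa H(\eta)&&\text{on }y=\eta.
\end{aligned}
\end{equation}
Here $g>0$ is gravity, $\kappa\ge0$ is the surface tension, and
\[
H(\eta)=\cn\Big(\frac{\nabla\eta}{J}\Big),\qquad J=\sqrt{1+|\nabla\eta|^2}.
\]
The energy carried by the column of water located at $x$ is
\[
e(t,x)=e_p(t,x)+\frac12\int_{-h}^{\eta(t,x)}|\nxy\phi|^2\dy,
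\qquad e_p=\frac g2\eta^2+\kappa(J-1),
\]
and $\int e\dx$ is conserved. The problem of local energy decay is to decide
whether this energy must leave every bounded region. In the quantitative form
which goes back to Morawetz~\cite{Morawetz}, one looks for a bound on
\begin{equation}\label{LE}
\int_0^T\int_{|x-x_0|<r}e(t,x)\dx\dt
\end{equation}
which is independent of $T$, or at least $o(T)$. The simplest conceivable
obstruction is a localized standing wave, that is, a time-periodic solution of
finite energy. Standing waves which are periodic in space do
exist~\cite{IoPlTo}.

For small solutions much is known. Small, smooth and localized data give rise
to global solutions which decay pointwise, in many of the cases considered
here~\cite{AD,DIPP,GMS,IoPu,Wang,Wu}. Ifrim, Pineau and Tataru~\cite{IPT} have
recently obtained global solutions and space-time bounds for
three-dimensional gravity waves in deep water without any localization, for
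data which are small in a critical Besov space. For large solutions, the
available rigidity results concern waves of permanent form: there is no
solitary gravity wave in two-dimensional deep water (Hur~\cite{Hur}, Ifrim
and Tataru~\cite{IT}), nor in three dimensions (Lokharu and
Nilsson~\cite{LN}).

The works closest to ours are those of Alazard, Ifrim and Tataru, which deal
with $d=1$. They bound \eqref{LE} uniformly in $T$ for gravity
waves~\cite{AIT1}, and for gravity-capillary waves with small Bond number
$\kappa/(gh^2)$~\cite{AIT2}. They assume that both $\eta$ and the velocity
remain small in scale-invariant Besov norms (and $\eta$ in $H^2$ if
$\kappa>0$). An appendix to~\cite{AIT1} allows larger two-dimensional
solutions, but the estimate given there is not uniform in the depth and does
not control the low frequencies of the potential. To our knowledge, no decay
estimate was known for large solutions in three dimensions, nor in
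two-dimensional deep water.

We show that a bound on the inclination of the surface by an explicit angle is
all that is needed (together with a lower bound on the water height, if
$h<\infty$). More precisely:
\begin{enumerate}[i)]
\item In three dimensions, for any angle below $30^\circ$, the
quantity~\eqref{LE} is $O(T^{1-\epsilon})$ for an explicit $\epsilon>0$. No
norm other than the energy has to remain bounded, and the energy need not be
small.
\item In two dimensions, for any angle below $\arcsin(2/3)\approx41.8^\circ$,
a Morawetz inequality holds uniformly in $T$. It controls the whole local
energy, for every depth and every Bond number.
\item In both cases there is no localized standing wave in this range.
\end{enumerate}
We do not know whether the restriction on the angle can be removed.

The method comes from control theory. To stabilize water waves in a
two-dimensional tank, Alazard~\cite{Stab} (see also~\cite{Obs,StabG}) combines
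the multiplier $m(x)\partial_x$ with a weighted equipartition identity. He then
uses a Rellich identity to convert the nonlinear boundary terms into interior
terms, which are absorbed by the energy under explicit pointwise conditions on
$\eta$. We apply this idea to free waves in an unbounded ocean. The new
difficulty is created by long waves, which in a tank are controlled by
Poincar\'e's inequality.

\section{Main results}

We use the unknowns of Zakharov~\cite{Zakharov} and
Craig--Sulem~\cite{CrSu}. With
\[
\psi=\phi|_{y=\eta},\quad
G(\eta)\psi=(\phi_y-\nabla\eta\cdot\nabla\phi)|_{y=\eta},\quad
N=\tfrac12|\nxy\phi|^2\big|_{y=\eta}-\phi_y|_{y=\eta}\,G(\eta)\psi,
\]
the last two equations in~\eqref{Euler} become
\begin{equation}\label{WW}
\partial_t\eta=G(\eta)\psi,\qquad \partial_t\psi+g\eta+N-\kappa H(\eta)=0.
\end{equation}

\begin{defi}[Regular solutions]
A solution of~\eqref{WW} on $[0,T]$ is called regular if
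\begin{enumerate}[i)]
\item $\eta,\psi\in C^1([0,T]\times\xR^d)$, and $\nabla^2\eta$ is continuous
and bounded;
\item $\phi$ satisfies the first two equations in~\eqref{Euler}, and
$\nxy\phi$ is bounded and continuous in $(t,x,y)$ up to the boundary;
\item $\Hr:=\sup_{t\in[0,T]}\int e(t,x)\dx$ is finite.
\end{enumerate}
\end{defi}

The bounds in $i)$ and $ii)$ serve only to justify the computations. Our
quantitative assumption involves an angle $\alpha$, and reads
\begin{equation}\label{angle}
|\nabla\eta|\le\tan\alpha,\qquad
\eta\ge-\frac{\sin\alpha}{1+\sin\alpha}\,h\qquad\text{on }[0,T]\times\xR^d.
\end{equation}
The second condition is void if $h=\infty$. The size of the momentum is
measured by
\[
\Pm=\Hr+\|\eta(0)\|_{H^{1/2}}^2+\|\eta(T)\|_{H^{1/2}}^2\in[0,+\infty].
\]

\begin{theo}[Three-dimensional waves]\label{T3}
Let $d=2$, $g>0$, $\kappa\ge0$, $h\in(0,+\infty]$, $E_0>0$ and
\[
0<\alpha<\frac\pi6,\qquad 0<s<s_*:=\frac{2-4\sin\alpha}{2-3\sin\alpha}.
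\]
There is a constant $C$, which depends only on these parameters, with the
following property. For every $T>0$, every regular solution on $[0,T]$
satisfying~\eqref{angle} and $\Hr\le E_0$, every $x_0\in\xR^2$ and every
$r\ge1$,
\[
\int_0^T\int_{|x-x_0|<r}e\dx\dt\le
Cr^s\min\big\{T^{1-s}\,\Pm,\;T^{1-2s/3}\big\}.
\]
\end{theo}

\begin{theo}[Two-dimensional waves]\label{T2}
Let $d=1$, $g>0$, $\kappa\ge0$, $h\in(0,+\infty]$, $E_0>0$ and
$0<\alpha<\arcsin(2/3)$. There is a constant $C$, which depends only on these
parameters, such that for every $T>0$, every regular solution on $[0,T]$
satisfying~\eqref{angle} and $\Hr\le E_0$, every $x_0\in\xR$ and every
$r\ge1$,
\[
\int_0^T\int_{|x-x_0|<r}e\dx\dt\le Cr\min\big\{\Pm,\;T^{1/5}\big\}.
\]
\end{theo}

\begin{rema}
$i)$ If $\kappa>0$ then $\Pm\le C\Hr$. In that case Theorem~\ref{T2}
bounds~\eqref{LE} by $Cr\Hr$, for all $T$.

$ii)$ The admissible angles are those of strongly nonlinear waves. For
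comparison, the inclination of Stokes waves and of solitary gravity waves
never exceeds $31.15^\circ$~\cite{Amick}.

$iii)$ The exponent $s_*$ tends to $1$ as $\alpha\to0$. We do not reach the
value $s=1$ in three dimensions.

$iv)$ Theorem~\ref{T2} has much weaker hypotheses than the main theorems
of~\cite{AIT1,AIT2}, but it does not contain them. Their constants are
uniform in $h\ge1$ and in the energy, and they measure the momentum in a
different norm.
\end{rema}

\subsection{On the Cauchy problem}
Smooth data of any size generate regular solutions for a short time
(see~\cite{Lannes}), and large waves may overturn~\cite{CCFGG}. The theorems
are therefore a priori estimates. They say that a wave cannot stay in a
bounded region unless it steepens, approaches the bottom or ceases to be
regular. They allow arbitrary growth of the higher Sobolev norms.

\subsection{Application to localized standing waves}

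\begin{coro}\label{Coro}
Let $d\in\{1,2\}$ and $0<\alpha<\arcsin(2/(d+2))$. Consider a solution defined
for all $t\ge0$, with constant finite energy, which is regular and
satisfies~\eqref{angle} on every interval $[0,T]$. Suppose that
$(\eta,\nxy\phi)$ is periodic in time or, more generally, that
\begin{equation}\label{tight}
\lim_{r\to\infty}\ \liminf_{T\to\infty}\ \frac1T\int_0^T\int_{|x|>r}e\dx\dt=0.
\end{equation}
Then the fluid is at rest.
\end{coro}
\begin{proof}
Periodicity implies~\eqref{tight} by dominated convergence on one period. By
Theorems~\ref{T3} and~\ref{T2}, the inner limit in~\eqref{tight} is equal to
the total energy for every $r$.
\end{proof}

Condition~\eqref{tight} holds as soon as $\{e(t,\cdot):t\ge0\}$ is relatively
compact in $L^1$, so almost periodic solutions are excluded as well. The
corollary says nothing about structures which travel at a nonzero mean speed.

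\subsection{Outline of the proof}

\textbf{First step.} In Section~\ref{S:id} we compute the time derivative of a
weighted momentum, corrected by a weighted equipartition term as
in~\cite{Stab}. The origin of the angles can be seen on a formal computation,
with $\kappa=0$, $h=\infty$ and no cut-off:
\[
\ddt\int\eta\Big(x\cdot\nabla\psi+\frac d2\psi\Big)\dx
=\iint_\Omega|\nabla\phi|^2\dy\dx+\frac d2\int\eta N\dx .
\]
A Rellich identity expresses $\int\eta N\dx$ as an interior integral, once an
extension of $\eta$ to the fluid has been chosen. The extension independent of
$y$ is the one used in~\cite{Stab}. The extension $y$ leads to the virial
theorem of Alazard and Zuily~\cite{AZ}. We take $(1+\nu)\eta-\nu y$ with
$\nu=\sin\alpha$, and obtain
\[
\int\eta N\dx\ge-\frac{\nu}{1-\nu}\iint_\Omega|\nabla\phi|^2\dy\dx .
\]
This is akin to the bound of Horgan and Payne~\cite{HP} for the constant in
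Friedrichs' inequality. It gives monotonicity if $\nu<2/(d+2)$.

\smallskip
\textbf{Second step.} When the weights are localized at a scale $R$, waves of
length comparable to $R$ produce errors of the same size as the main terms.
We use the fact that the equations are energy supercritical. As $R\to\infty$,
a solution of finite energy becomes small at the scale $R$, although its slope
does not, and its long wave components obey the linearized equations. In two
dimensions (Section~\ref{S:2D}) these components are handled by explicit
corrections of the multiplier. The correction used in deep water is a
flat-surface version of the momentum density introduced in~\cite{AIT1}, from
which we also take the translation invariant local energy norm. In three
dimensions (Section~\ref{S:3D}) we use a smoothing estimate in the sense of
Kato~\cite{Kato} and an iteration over scales of Morrey--Campanato type.

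\section{An integral identity}\label{S:id}

\begin{nota*}
From now on we consider a regular solution satisfying~\eqref{angle} and
$\Hr\le E_0$, with $\nu:=\sin\alpha<2/3$. The positive constants $c,C$ depend
only on the parameters in the theorems, and any other dependence is indicated.
We have $|\nabla\eta|\le1$, $\eta\ge-h/2$ and
\[
|\eta|+\kappa|\nabla\eta|\le C\sqrt e .
\]
Since $\eta$ is $1$-Lipschitz and bounded in $L^2$, there is a constant
$A\ge1$ such that $|\eta|\le A$. If $h<\infty$ we take $A\ge h$. We denote by
$B_R$ the ball $\{|x|<R\}$, and fix $\chi\in C_0^\infty(B_1)$ with
$0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. We set
\[
\Er_R(t)=\int_{B_R}e\dx,\quad \Pm_R=\min\{\Pm,R^{d/4}\},\quad
h_R=\min\{h,R\},\quad G_0=|D_x|\tanh(h|D_x|),
\]
where $G_0=|D_x|$ if $h=\infty$. Note that $\Hr\le C\Pm_R$ for $R\ge1$.
Finally, $\ell$ denotes $h$ if $h<\infty$, and any number $\ell\ge2A$ if
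$h=\infty$, and $\Omega_\ell=\Omega\cap\{y>-\ell\}$.
\end{nota*}

We first record the Rellich identities. They are proved in
Appendix~\ref{A:Rellich}.

\begin{lemm}\label{L:Rellich}
Let $m\in C_0^\infty(\xR^d;\xR^d)$, and let $\mu=\mu(x,y)$ be Lipschitz and
compactly supported in $x$. Write
$\nabla m(V,V)=\sum\partial_im_jV_iV_j$. Then
\begin{align}
\int\big(G(\eta)\psi\,m\cdot\nabla\psi+N\,m\cdot\nabla\eta\big)\dx
&=\iint_{\Omega_\ell}\Big(\nabla m(\nabla\phi,\nabla\phi)
-\frac{\cn m}2|\nxy\phi|^2\Big)\dy\dx\notag\\
&\quad+\int(\phi_y\,m\cdot\nabla\phi)|_{y=-\ell}\dx,\label{R1}\\
\int\mu|_{y=\eta}\,N\dx
&=\iint_{\Omega_\ell}\Big(\frac{\mu_y}2(|\nabla\phi|^2-\phi_y^2)
-\phi_y\nabla\mu\cdot\nabla\phi\Big)\dy\dx\notag\\
&\quad+\frac12\int\big(\mu(|\nabla\phi|^2-\phi_y^2)\big)\big|_{y=-\ell}\dx.
\label{R2}
\end{align}
Moreover, for $k\in W^{1,\infty}(\xR^d)\cap L^1(\xR^d)$,
\begin{equation}\label{weakN}
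\Big|\int kN\dx\Big|+\Big|\int k\,|\nabla\phi|^2\big|_{y=-h}\dx\Big|
\le C\int(|k|+|\nabla k|)\,e\dx,
\end{equation}
the second term being omitted if $h=\infty$.
\end{lemm}

\begin{prop}\label{P:id}
Let $m\in C_0^\infty(\xR^d;\xR^d)$, $q\in C_0^\infty(\xR^d)$ and $a=\cn m-q$.
Then
\begin{multline}\label{id}
\ddt\int\eta\,m\cdot\nabla\psi\dx+\int q\eta\,\partial_t\psi\dx
+\iint_{\Omega_\ell}q|\nxy\phi|^2\dy\dx\\
=\int\Vr\dx+\iint_{\Omega_\ell}\Qr(\nabla\phi,\phi_y)\dy\dx+\Br+\Rr,
\end{multline}
where $|\Rr|\le C\ell\int|\nabla a|\,e\dx$ and
\begin{align*}
\Vr&=g\Big(\frac{\cn m}2-q\Big)\eta^2
+\kappa\,\frac{\nabla m(\nabla\eta,\nabla\eta)+a|\nabla\eta|^2}{J}
-\kappa(J-1)\cn m,\\
\Qr(V,W)&=\nabla m(V,V)+\Big(q-\frac{\cn m}2\Big)(|V|^2+W^2)\\
&\quad+a\Big(\frac\nu2(W^2-|V|^2)-(1+\nu)W\,\nabla\eta\cdot V\Big),\\
\Br&=\int\Big(\phi_y\,m\cdot\nabla\phi
+\frac a2\big((1+\nu)\eta+\nu\ell\big)(|\nabla\phi|^2-\phi_y^2)\Big)
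\Big|_{y=-\ell}\dx .
\end{align*}
\end{prop}
\begin{proof}
Put $\zeta=\cn(m\eta)-q\eta=m\cdot\nabla\eta+a\eta$. By an integration by
parts and~\eqref{WW}, the first two terms of~\eqref{id} add up to
\[
\int G(\eta)\psi\,m\cdot\nabla\psi\dx
+\int\zeta\,\big(g\eta+N-\kappa H(\eta)\big)\dx .
\]
We have $\int\zeta\eta\dx=\int(\frac12\cn m-q)\eta^2\dx$. Next,
$-\int\zeta H(\eta)\dx=\int J^{-1}\nabla\zeta\cdot\nabla\eta\dx$ and
\[
\frac{\nabla\zeta\cdot\nabla\eta}{J}
=\frac{\nabla m(\nabla\eta,\nabla\eta)+a|\nabla\eta|^2
+\eta\nabla a\cdot\nabla\eta}{J}+m\cdot\nabla(J-1).
\]
The remaining terms are given by~\eqref{R1}, and by~\eqref{R2} with
$\mu=a((1+\nu)\eta-\nu y)$, whose trace on the surface is $a\eta$. We
obtain~\eqref{id} with
\[
\Rr=\kappa\int\frac{\eta\nabla a\cdot\nabla\eta}{J}\dx
-\iint_{\Omega_\ell}\big((1+\nu)\eta-\nu y\big)\phi_y\nabla a\cdot\nabla\phi
\dy\dx .
\]
The bound on $\Rr$ follows since $|\eta|+|y|\le C\ell$ in $\Omega_\ell$.
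\end{proof}

The next lemma is where the value of the angle matters.

\begin{lemm}\label{L:pos}
Let $\gamma>\frac{\nu}{2(1-\nu)}$. There are $\beta\in(\frac14,\frac12)$ and
$c>0$, depending only on $\gamma$ and $\alpha$, such that the following holds.
At any point where $w:=\cn m\ge0$, $q=\beta w$ and
$\nabla m(V,V)\ge\gamma w|V|^2$ for all $V$, we have
\[
\Vr\ge cw\,e_p,\qquad \Qr(V,W)\ge cw\,(|V|^2+W^2).
\]
\end{lemm}
\begin{proof}
For $\beta=1/2$ we have
\[
\Qr(V,W)\ge w\Big(\big(\gamma-\frac\nu4\big)|V|^2+\frac\nu4W^2
-\frac{1+\nu}2\tan\alpha\,|V||W|\Big).
\]
The form in parentheses is positive definite if
$(1+\nu)^2\tan^2\alpha<\nu(4\gamma-\nu)$. Since
$\tan^2\alpha=\nu^2/(1-\nu^2)$, this is our assumption on $\gamma$. Changing
$\beta$ modifies $\Qr$ by $O(|\beta-\frac12|)\,w(|V|^2+W^2)$, so the bound on
$\Qr$ holds for some $\beta\in(\frac14,\frac12)$. For this $\beta$, using
$|\nabla\eta|^2/J=(J-1)(1+1/J)$ and $1/J\ge\cos\alpha$, we find
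\[
\Vr\ge\Big(\frac12-\beta\Big)gw\eta^2
+\Big(\big(\gamma+\frac12\big)(1+\cos\alpha)-1\Big)\kappa w(J-1).
\]
The last coefficient is positive, because $\gamma+\frac12>\frac1{2(1-\nu)}$
and $1+\cos\alpha\ge2-\nu$.
\end{proof}

To study long waves we compare $\Omega$ with $S=\xR^d\times(-h,0)$. Set
$b=\min\{2|\eta|,h\}$ and
\[
\Sigma(x,z)=\big(x,\;z+\eta(x)(1+z/b(x))_+\big),\qquad\tphi=\phi\circ\Sigma,
\]
with $\Sigma(x,z)=(x,z)$ where $\eta(x)=0$. Thus $\tphi|_{z=0}=\psi$, and
$\tphi=\phi$ for $z<-b(x)$. For $R\ge2A$, the map $\Sigma$ sends
$S_R=B_R\times(-h_R,0)$ onto $Q_R=\Omega\cap\{|x|<R,\ y>-R\}$. We define
\[
\Lr_R(t)=R^{-2}\min_{\bar c\in\xR}\Big(\iint_{S_R}|\tphi-\bar c|^2\dz\dx
+h_R\int_{B_R}|\psi-\bar c|^2\dx\Big).
\]
We call $c_R(t)$ the minimizer, and put $\psi_R^\flat=\chi(x/R)(\psi-c_R)$.
Let $\Sr_0$ be the space of functions whose Fourier transform belongs to
$C_0^\infty(\xR^d\setminus\{0\})$. The following facts are proved in
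Appendix~\ref{A:flat}.

\begin{lemm}\label{L:flat}
$i)$ The map $\Sigma\colon S\to\Omega$ is bi-Lipschitz with constant $C$. We
have $\int_{-h}^0|\nxz\tphi|^2\dz\le Ce$ and
$\|G_0^{1/2}\psi\|_{L^2}^2\le C\Hr$.

$ii)$ There is a vector field $F\in L^2(S)$, vanishing for $z<-b(x)$, such that
\[
\Delta_{x,z}\tphi=-\cn_{x,z}F,\qquad \int_{-h}^0|F|\dz\le C\sqrt{|\eta|\,e}.
\]
Let $k\in\Sr_0$, or let $k$ be a Poisson kernel if $d=1$ and $h=\infty$. Let
$\Phi$ be the harmonic extension of $k$ to $S$, with Neumann condition at the
bottom. Then
\begin{equation}\label{linG}
\int\big(k\,G(\eta)\psi-\psi\,G_0k\big)\dx=\iint_SF\cdot\nxz\Phi\dz\dx .
\end{equation}

$iii)$ For $\rho\ge R\ge2A$,
\begin{gather}
\Lr_R+\|G_0^{1/2}\psi_R^\flat\|_{L^2}^2\le C\Er_R,\label{Poinc}\\
R^{-1}h_R^{1/2}\,\|\psi-c_R\|_{L^2(B_\rho)}\le C(\rho/R)^2\,\Er_\rho^{1/2}.
\label{growth}
\end{gather}

$iv)$ If $R\ge2A$ and $m$ is supported in $B_{R/2}$ then, at $t=0$ and at
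$t=T$,
\begin{equation}\label{mom}
\Big|\int\eta\,m\cdot\nabla\psi\dx\Big|\le C\|m\|_{W^{1,\infty}}\Pm_R .
\end{equation}
\end{lemm}

\section{Two-dimensional waves}\label{S:2D}

This section contains the proof of Theorem~\ref{T2}. Since $\nu<2/3$,
Lemma~\ref{L:pos} applies with $\gamma=1$ and provides a number $\beta$. Let
$n$ be a large parameter, and set
\[
R=n^3,\qquad w(x)=\chi\Big(\frac x{2R}\Big),\qquad
Z=\sup_{x_0\in\xR}\int_0^T\int_{|x-x_0|<R}e\dx\dt\le T\Hr .
\]
A function $f(t)$ is called \emph{negligible} if $\int_0^T|f|\dt\le\eps(n)Z$,
where $\eps(n)\to0$ as $n\to\infty$, uniformly with respect to $T$ and to the
solution. We write $f_1\simeq f_2$ if $f_1-f_2$ is negligible, and
$f_1\succeq f_2$ if $f_1-f_2$ is bounded below by a negligible function.

We introduce a length $L\in[n,n^2]$ and a smoothing operator $\Pi$.
\begin{itemize}
\item If $h<\infty$, we take $L=n$ and $\Pi=(1-L^2\partial_x^2)^{-1}$. Recall
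that $\ell=h$.
\item If $h=\infty$, we choose $L\in[n,n^2]$ such that
\begin{equation}\label{pigeon}
L\int_0^T\int w\,|\nxy\phi|^2\big|_{y=-L}\dx\dt\le\frac{4Z}{\log n}.
\end{equation}
This is possible because $\int_0^T\iint_\Omega w|\nxy\phi|^2\le4Z$. We take
$\ell=L$ and $\Pi=P_{L/2}$, where $P_\lambda=e^{-\lambda|D_x|}$ is the
convolution with $p_\lambda(x)=\lambda/(\pi(\lambda^2+x^2))$.
\end{itemize}
In both cases, $\Pi$ and $P:=\Pi^2$ are convolutions with even probability
densities $\varpi$ and $p$, and $p\le CL/(L^2+x^2)$, $|p'|\le Cp/L$. In
particular $Pe\le C/L$, and likewise $P_\lambda e\le C/\lambda$. We shall use
repeatedly that, if $K$ is the convolution with a probability density, then
\[
(K\sqrt e)^2\le Ke,\qquad\int_0^T\int_{|x-x_0|<R}Ke\dx\dt\le Z .
\]

\begin{lemm}\label{L:comm}
If $|f|\le C\sqrt e$, then
\[
\int wf\,Pf\dx\simeq\int w(\Pi f)^2\dx\succeq\int w(Pf)^2\dx .
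\]
\end{lemm}
\begin{proof}
Set $\Gamma(x,x')=\varpi(x-x')(w(x)-w(x'))$. The first integral minus the
second equals $\iint\Gamma\,f(x)\,\Pi f(x')\dx\dx'$. By Jensen's inequality,
the third minus the second is at most $\iint\Gamma\,(\Pi f(x'))^2\dx\dx'$. For
fixed $u$, the function $w(\cdot+u)-w$ is $O(\min\{1,|u|/R\})$ and is supported
in two intervals of length $4R$. Hence both double integrals are bounded in
$L^1(0,T)$ by $CZ\int\varpi(u)\min\{1,|u|/R\}\dd u$. They are negligible since
$R/L\ge n$.
\end{proof}

Given $\rho\ge4R$, we define $m(x)=\chi(x/\rho)\int_0^xw$, $q=\beta w$ and
\[
\Mr(t)=\int\eta\,m\psi_x\dx+\beta\int w\eta\,(\psi-P\psi)\dx .
\]
The symbol of $1-P$ is $O(\min\{1,L|\xi|\})$, so
$\|\psi-P\psi\|_{L^2}\le C_n\|G_0^{1/2}\psi\|_{L^2}$. Together
with~\eqref{mom}, this gives
\begin{equation}\label{M2D}
|\Mr(0)|+|\Mr(T)|\le C_n\Pm_\rho .
\end{equation}
For $|x|<2R$ we have $m_x=w$ and $\Qr=w\Qr_0$, where
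\[
\Qr_0(V,W)=c_1V^2+c_2W^2-c_3\eta_xVW,\qquad
c_1=\frac12+\beta-\frac{(1-\beta)\nu}2>\beta,
\]
and $c_2,c_3$ are constants. By Lemma~\ref{L:pos},
$w\Qr_0(V,W)\ge cw(V^2+W^2)$.

\begin{lemm}\label{L:2D}
Set $\Br'=0$ if $h<\infty$, and
$\Br'=\frac12\iint_{y<-L}w(\phi_x^2-\phi_y^2)\dy\dx$ if $h=\infty$. Set also
\[
Y=\int w(\psi-P\psi)G(\eta)\psi\dx-\iint_{\Omega_\ell}w|\nxy\phi|^2\dy\dx .
\]
Then, uniformly in $\rho$,
\begin{multline*}
\frac{\mathrm{d}\Mr}{\mathrm{d}t}+\frac{C_n\Hr}{\rho}\succeq
c\int we_p\dx+\iint_{\Omega_\ell}w\Qr_0(\phi_x,\phi_y)\dy\dx\\
+\Br'+\beta Y+\beta g\int w(\Pi\eta)^2\dx .
\end{multline*}
\end{lemm}
\begin{proof}
The derivative of $\Mr$ is the left-hand side of~\eqref{id} plus
$\beta Y-\beta\int w\eta P\partial_t\psi\dx$. We examine the right-hand side
of~\eqref{id}. If $h<\infty$, the first term of $\Br$ vanishes. If $h=\infty$,
we compare~\eqref{R1} at the level $L$ and along a sequence of levels $\ell_j$
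tending to infinity on which $\int|\nxy\phi|^2|_{y=-\ell_j}\dx\to0$. This gives
\[
\int(m\phi_x\phi_y)|_{y=-L}\dx
=\frac12\iint_{y<-L}m_x(\phi_x^2-\phi_y^2)\dy\dx .
\]
After this substitution only derivatives of $m$ appear. For $|x|\ge2R$ we have
$q=0$ and $|m_x|+|m_{xx}|\le CR/\rho$. Also
$\int|\nxy\phi|^2|_{y=-\ell}\dx\le C\Hr$, by~\eqref{weakN} or by the mean
value property. So this region contributes at most $C_n\Hr/\rho$.

For $|x|<2R$ we have $\Vr\ge cwe_p$. The contribution of this region to $\Rr$
is negligible, because $\ell/R\to0$. Its contribution to the second term of
$\Br$ is nonnegative by~\eqref{angle} if $h<\infty$, and negligible
by~\eqref{pigeon} if $h=\infty$.

It remains to consider
\[
-\int w\eta P\partial_t\psi\dx
=g\int w\eta P\eta\dx+\int P(w\eta)N\dx-\kappa\int w\eta PH(\eta)\dx .
\]
Lemma~\ref{L:comm} applies to the first term. The third is negligible, since
$\kappa|PH(\eta)|\le CL^{-1}P\sqrt e$. For the second, let $k=P(w\eta)$. Then
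$|k|+|k_x|\le CP(w|\eta|)$. This is $O(L^{-1/2})$ everywhere, and
$O(L\sqrt R/x^2)$ for $|x|\ge4R$. As $L\le R$, we get
$|k|+|k_x|\le CL^{-1/2}(1+|x|/R)^{-2}$, and $\int kN\dx$ is negligible
by~\eqref{weakN}.
\end{proof}

In finite depth, long waves act as a slowly varying current, which we separate
from the rest of the flow.

\begin{lemm}\label{L:finite}
If $h<\infty$, then
\[
\iint_\Omega w\Qr_0(\phi_x,\phi_y)\dy\dx+\beta Y\succeq
c\iint_\Omega w|\nxy\phi|^2\dy\dx .
\]
\end{lemm}
\begin{proof}
Introduce
\[
j=\int_{-h}^\eta\phi_x\dy,\qquad U=\frac1hPj,\qquad
\bar\phi=\frac1h\int_{-h}^0\tphi\dz .
\]
The quantities $j$, $\bar\phi_x$, $\psi-\bar\phi$ and $\phi-\bar\phi$ are
$O(\sqrt e)$, and $|U|+|U_x|\le C\sqrt{Pe}\le CL^{-1/2}$. Since $\tphi=\phi$
below $-b(x)$, we also have $|j-h\bar\phi_x|\le C\sqrt{|\eta|e}$. Using
$P|\eta|\le CL^{-1/2}$, we deduce that
\[
|\partial_xP\psi-U|\le CL^{-1}P\sqrt e+CP\sqrt{|\eta|e}\le CL^{-1/4}\sqrt{Pe}.
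\]
Here $p(x)=\frac1{4L}(1+\frac{|x|}L)e^{-|x|/L}$, so
$\int_{|x|}^\infty p\le2Lp(x)$. It follows that
$|\bar\phi-P\bar\phi|\le2LP|\bar\phi_x|$, and hence
$|\phi-P\psi|\le C\sqrt e+CL\sqrt{Pe}$. Green's formula with the test function
$w(\phi-P\psi)$ now gives
\[
Y=-\int wj\,\partial_xP\psi\dx+\iint_\Omega w_x(\phi-P\psi)\phi_x\dy\dx
\simeq-\int wUj\dx .
\]

Next we write
\[
\Qr_0(\phi_x,\phi_y)=\Qr_0(\phi_x-U,\phi_y)+2c_1U\phi_x-c_1U^2
-c_3U\eta_x\phi_y ,
\]
and we claim that $\iint_\Omega wU\eta_x\phi_y\dy\dx$ is negligible. Let
$\tau=L^{-1/2}$, which is less than $h/2$ for large $n$, and
\[
\Theta(x)=\frac1\tau\int_0^\tau\big(\phi(x,\eta-u)-\phi(x,-h+u)\big)\dd u .
\]
Then $|\int_{-h}^\eta\phi_y\dy-\Theta|\le C\sqrt{\tau e}$ and
$|\Theta|+|\Theta_x|\le C\sqrt{e/\tau}$. Therefore
\begin{align*}
\Big|\iint_\Omega wU\eta_x\phi_y\dy\dx\Big|
&\le C\sqrt\tau\int w|U|\sqrt e\dx+\Big|\int\eta\,\partial_x(wU\Theta)\dx\Big|\\
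&\le CL^{-1/4}\int_{|x|<2R}(e+Pe)\dx,
\end{align*}
which proves the claim. Finally, by Lemma~\ref{L:comm} and the bound
$|\eta|U^2\le CL^{-1/2}(e+Pe)$,
\[
\int wUj\dx\succeq h\int wU^2\dx\simeq\iint_\Omega wU^2\dy\dx .
\]
The term $\int wUj\dx$ appears with the total coefficient $2c_1-\beta>0$. The
left-hand side in the lemma is thus
\[
\succeq\iint_\Omega w\big(\Qr_0(\phi_x-U,\phi_y)+(c_1-\beta)U^2\big)\dy\dx
\ge c\iint_\Omega w|\nxy\phi|^2\dy\dx .\qedhere
\]
\end{proof}

In deep water the term $\Br'$ has no sign, and we need one more multiplier.

\begin{lemm}\label{L:deep}
Assume that $h=\infty$, and set
\[
\Mr'(t)=2\int_{L/2}^\infty\int w\,P_\lambda\eta\;|D_x|P_\lambda\psi\dx\dd\lambda .
\]
Then $|\Mr'|\le C_n\Hr$, the function $Y$ is negligible, and
\[
\frac{\mathrm{d}\Mr'}{\mathrm{d}t}\simeq
2\iint_{y<-L/2}w\phi_y^2\dy\dx-g\int w(\Pi\eta)^2\dx .
\]
\end{lemm}
\begin{proof}
The first bound follows from $|P_\lambda\eta|\le C\lambda^{-1/2}\|\eta\|_{L^2}$
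and $\big||D_x|P_\lambda\psi\big|\le C\lambda^{-1}\|G_0^{1/2}\psi\|_{L^2}$.

The function $v(x,z)=\tphi(x,z)-P_{-z}\psi(x)$ has finite Dirichlet integral,
vanishes on $z=0$ and satisfies $\Delta_{x,z}v=-\cn_{x,z}F$. So
$v(X)=-\iint_S\nabla_{X'}\mathcal G(X,X')\cdot F(X')\dd X'$, where
$\mathcal G$ is the Green function of the half-plane. In complex notation,
\[
\mathcal G(X,X')=\frac1{2\pi}\log\frac{|X'-\bar X|}{|X'-X|},\qquad
\partial_{X'}\mathcal G=\frac1{4\pi}\,\frac{\bar X-X}{(X'-X)(X'-\bar X)} .
\]
Let $X=x-i\lambda$ with $\lambda\ge4A$, and $X'=x'+iz'$ with $-2A\le z'\le0$.
The last formula shows that
$|\nabla_{X'}\mathcal G|+\lambda|\nabla_X\nabla_{X'}\mathcal G|
\le Cp_\lambda(x-x')$. Since $\int|F|\dz\le C\sqrt e$, we obtain
\begin{equation}\label{v}
|v(x,-\lambda)|+\lambda|\nxz v(x,-\lambda)|\le C\sqrt{P_\lambda e(x)}.
\end{equation}
We also apply~\eqref{linG} with $k=p_\lambda(x-\cdot)$. The gradient of its
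harmonic extension is $O(k/\lambda)$ on the support of $F$. Combining this
with~\eqref{v}, we get
\begin{equation}\label{v2}
\big||D_x|P_\lambda\psi-\phi_y(\cdot,-\lambda)\big|
+\big|P_\lambda G(\eta)\psi-\phi_y(\cdot,-\lambda)\big|
\le C\lambda^{-1}\sqrt{P_\lambda e}.
\end{equation}

Since $|D_x|P_\lambda=-\partial_\lambda P_\lambda$, the equations~\eqref{WW}
give
\begin{align*}
\partial_t\big(P_\lambda\eta\;|D_x|P_\lambda\psi\big)
&=P_\lambda G(\eta)\psi\;|D_x|P_\lambda\psi
+\frac g2\partial_\lambda(P_\lambda\eta)^2\\
&\quad-P_\lambda\eta\;|D_x|P_\lambda\big(N-\kappa H(\eta)\big).
\end{align*}
We multiply by $2w$ and integrate in $x$ and $\lambda$. By~\eqref{v2} and the
Cauchy--Schwarz inequality, the first term yields
$2\iint_{y<-L/2}w\phi_y^2$, with an error $O(L^{-1/2}Z)$ in $L^1(0,T)$. The
second yields $-g\int w(\Pi\eta)^2$. For the third, \eqref{weakN} and an
integration by parts show that
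\[
\big||D_x|P_\lambda N\big|\le C\lambda^{-1}P_\lambda e,\qquad
\kappa\big||D_x|P_\lambda H(\eta)\big|\le C\lambda^{-2}\sqrt{P_\lambda e}.
\]
As $|P_\lambda\eta|\le C\sqrt{P_\lambda e}\le C\lambda^{-1/2}$, the third term
is $O(\lambda^{-3/2}P_\lambda e)$, and its contribution is negligible.

To estimate $Y$, set $\phi^L=\phi(\cdot,-L)$, $v^L=v(\cdot,-L)=\phi^L-P\psi$
and
\[
\Theta=\phi-\phi^L+\vartheta v^L,\qquad\vartheta(y)=\min\{1,2+2y/L\}.
\]
Then $\Theta=\psi-P\psi$ on the surface and $\Theta=0$ on $y=-L$. By Green's
formula,
\[
Y=\iint_{\Omega_L}\Big(-w\phi_x\phi^L_x+w\nxy\phi\cdot\nxy(\vartheta v^L)
+w_x\Theta\phi_x\Big)\dy\dx .
\]
By~\eqref{v} we have $|\nxy(\vartheta v^L)|\le CL^{-1}\sqrt{Pe}$ and
$|\Theta|\le C\sqrt{Le}+C\sqrt{Pe}$. Using also~\eqref{pigeon}, we see that
the three terms are bounded in $L^1(0,T)$ by $CZ/\sqrt{\log n}$, $CZ/\sqrt L$
and $CZL/R$ respectively.
\end{proof}

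We can now conclude. Put $\Mr'=0$ if $h<\infty$. If $h=\infty$, observe that
\[
\Br'+2\beta\iint_{y<-L/2}w\phi_y^2\dy\dx\ge c\iint_{y<-L}w|\nxy\phi|^2\dy\dx,
\]
because $\beta>1/4$. Lemmas~\ref{L:2D}, \ref{L:finite} and~\ref{L:deep} thus
give, for every depth,
\[
\ddt(\Mr+\beta\Mr')+\frac{C_n\Hr}\rho\succeq c\int we\dx .
\]
We integrate in time and use~\eqref{M2D}. The same argument applies to every
translate of the solution, so that
\[
cZ\le C_n\big(\Pm_\rho+T\Hr/\rho\big)+\eps(n)Z .
\]
We fix $n$ so large that the last term can be absorbed. Letting
$\rho\to\infty$, we find $Z\le C\Pm$. For $T\ge1$, the choice
$\rho=\max\{4R,T^{4/5}\}$ gives $Z\le CT^{1/5}$. For $T\le1$ this follows from
$Z\le T\Hr$. An interval of length $2r\ge2$ is covered by at most $2r$
intervals of length $2R$, and Theorem~\ref{T2} is proved.

\section{Three-dimensional waves}\label{S:3D}

We turn to Theorem~\ref{T3}. We may assume that $x_0=0$. Fix
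$\sigma=(s+s_*)/2<1$. The inequality $\sigma<s_*$ is equivalent to
\[
\gamma:=\frac{1-\sigma}{2-\sigma}>\frac\nu{2(1-\nu)},
\]
and we let $\beta$ be given by Lemma~\ref{L:pos}. We shall use the weighted
energy
\[
\Er_R^*(t)=\int(1+|x|/R)^{-\sigma}e\dx\le\Hr,
\]
which satisfies
\begin{equation}\label{star}
\Er_\rho\le C(\rho/R)^\sigma\Er_R^*\quad\text{for }\rho\ge R/2,\qquad
\Er_R^*\le C\sum_{j\ge0}2^{-j\sigma}\Er_{2^jR}.
\end{equation}
The multiplier method gives the decay of the energy from one scale to the
next, up to the long wave term $\Lr_R$.

\begin{prop}\label{P:scale}
There is a constant $C_0$ such that, for every $\delta\in(0,1/4)$, there are
$C_\delta$ and $R_\delta$ for which
\[
\int_0^T\Er_{\delta R}\dt\le C_0\delta^\sigma\int_0^T\Er_R^*\dt
+C_\delta\int_0^T\Lr_R\dt+C_\delta R\,\Pm_R\qquad\text{for all }R\ge R_\delta .
\]
\end{prop}
\begin{proof}
Set $w_0=(\delta^2+|x/R|^2)^{-\sigma/2}$, $w=\cn(xw_0)$ and
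\[
m=\chi(2x/R)\,xw_0,\qquad q=\beta\chi(2x/R)\,w .
\]
The matrix $\nabla(xw_0)$ is symmetric, with eigenvalues $w_0$ and
$(1-\sigma\vartheta)w_0$, where $\vartheta=|x/R|^2/(\delta^2+|x/R|^2)<1$. So
$w\ge w_0$, and the hypotheses of Lemma~\ref{L:pos} hold on $B_{R/4}$. We have
$w\ge\delta^{-\sigma}/2$ on $B_{\delta R}$. Outside $B_{R/4}$ we have
$|\nabla m|+|q|\le C$, with $C$ independent of $\delta$. Everywhere,
\[
R^{-1}|m|+|\nabla m|+|q|+R\,(|\nabla q|+|\nabla a|)\le C_\delta .
\]
Let $\langle f\rangle=\int qf\dx/\int q\dx$ and
\[
\Mr(t)=\int\eta\,m\cdot\nabla\psi\dx+\int q\eta\,(\psi-\langle\psi\rangle)\dx .
\]
Since $|\langle\psi\rangle-c_R|\le C_\delta R^{-1}\|\psi-c_R\|_{L^2(B_R)}$, we
have
\begin{equation}\label{mean}
\iint_{Q_R}|\phi-\langle\psi\rangle|^2\dy\dx
+h_R\int_{B_R}|\psi-\langle\psi\rangle|^2\dx\le C_\delta R^2\Lr_R .
\end{equation}
With~\eqref{Poinc} and~\eqref{mom}, this shows that
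$|\Mr(0)|+|\Mr(T)|\le C_\delta R\Pm_R$. By~\eqref{id} and Green's formula,
\[
\frac{\mathrm{d}\Mr}{\mathrm{d}t}=\int\Vr\dx+\iint_{\Omega_\ell}\Qr\dy\dx
+\Br+\Rr+Y_1+Y_2+Y_3,
\]
where
\begin{gather*}
Y_1=\iint_{\Omega_\ell}(\phi-\langle\psi\rangle)\nabla q\cdot\nabla\phi\dy\dx,
\qquad
Y_2=\int q\,\big((\phi-\langle\psi\rangle)\phi_y\big)\big|_{y=-\ell}\dx,\\
Y_3=-\langle\eta\rangle\int q\,\partial_t\psi\dx
=g\langle\eta\rangle^2\int q\dx
+\langle\eta\rangle\int q\,(N-\kappa H(\eta))\dx .
\end{gather*}
If $h=\infty$ we take $\ell=\theta R$, where $\theta=\theta(\delta)\le1/4$ is
so small that $|\Rr|\le\Er_R$. If $h<\infty$ the same bound holds for large
$R$. By Lemma~\ref{L:pos},
\[
\int\Vr\dx+\iint_{\Omega_\ell}\Qr\dy\dx\ge
c\delta^{-\sigma}(\Er_{\delta R}-\Er')-C\Er_R,
\]
where $\Er'$ is the kinetic energy in $\Omega\cap\{|x|<\delta R,\ y<-\ell\}$.
By~\eqref{mean}, $|Y_1|\le\Er_R+C_\delta\Lr_R$. We have
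$|\langle\eta\rangle|\le C_\delta R^{-1}\Er_R^{1/2}$ and, by~\eqref{weakN},
\[
\Big|\int q\,(N-\kappa H(\eta))\dx\Big|
\le C_\delta\Er_R+C\|\nabla q\|_{L^2}\Er_R^{1/2}\le C_\delta\Er_R^{1/2}.
\]
Hence $Y_3\ge-\Er_R$ for large $R$.

If $h<\infty$, then $Y_2=\Er'=0$. The integrand of $\Br$ is nonnegative on
$B_{R/4}$ by~\eqref{angle}. Applying~\eqref{weakN} with $k=\chi(x/R)$, we
deduce that $\Br\ge-C\Er_R$.

If $h=\infty$ and $\theta R\ge2A$, then~\eqref{mean} and interior estimates
for harmonic functions give
\[
|\phi-\langle\psi\rangle|^2+R^2|\nxy\phi|^2\le C_\delta R^{-1}\Lr_R
\qquad\text{for }|x|\le R/2,\quad -R/2\le y\le-\theta R .
\]
So $|\Br|$, $|Y_2|$ and the part of $\Er'$ located above $y=-R/2$ are bounded
by $C_\delta\Lr_R$. For $|x|<\delta R$ and $y<-R/2$, the mean value property
gives $|\nxy\phi|^2\le C|y|^{-3}\Er_{|y|}$. By~\eqref{star}, the rest of $\Er'$
is at most $C\delta^2\Er_R^*$.

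In both cases we have shown that
\[
c\delta^{-\sigma}\Er_{\delta R}\le
\frac{\mathrm{d}\Mr}{\mathrm{d}t}+C\Er_R^*+C_\delta\Lr_R,
\]
with $c$ and $C$ independent of $\delta$. It remains to integrate in time.
\end{proof}

At a given time, $\Lr_R$ may well be comparable to $\Er_R^*$. We now show that
it is much smaller on average.

\begin{prop}\label{P:long}
For every $\eps>0$ there are $C_\eps$ and $R_\eps$ such that
\[
\int_0^T\Lr_R\dt\le\eps\int_0^T\Er_R^*\dt+C_\eps R\,\Hr
\qquad\text{for all }R\ge R_\eps .
\]
\end{prop}

For $f\in\Sr_0$, set $f_R(x)=R^{-1}f(x/R)$ and
\[
\Psi_R(f)=R^{-1}h_R^{1/2}\int f_R\,\psi\dx .
\]
This quantity is unchanged if a constant is added to $\psi$. Summing over
dyadic annuli with~\eqref{growth} and~\eqref{star}, we see that
\begin{equation}\label{Psi}
|\Psi_R(f)|^2\le C_f\,\Er_R^* .
\end{equation}
Proposition~\ref{P:long} follows at once from the next two lemmas.

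\begin{lemm}
For every $\eps>0$ there are finitely many real functions
$f^1,\dots,f^n\in\Sr_0$ and a number $R_\eps$, independent of the solution,
such that at all times
\[
\Lr_R\le\eps\Er_R^*+\sum_{i=1}^n|\Psi_R(f^i)|^2\qquad\text{for all }R\ge R_\eps .
\]
\end{lemm}
\begin{proof}
Let $(k^i)$ be a sequence which is dense, for the Schwartz topology, in the
set of real functions in $\Sr_0$. If the lemma is false, there are
$R_n\to\infty$ and states $(\eta_n,\phi_n)$, satisfying our standing
assumptions, for which
\[
\Lr_{R_n}>\eps\Er_{R_n}^*+\sum_{i\le n}|\Psi_{R_n}(nk^i)|^2 .
\]
Define
\[
\varphi_n(x,z)=(h_{R_n}/\Lr_{R_n})^{1/2}
\big(\tphi_n(R_nx,h_{R_n}z)-c_{R_n}\big),
\]
for $-1<z<0$ if $h<\infty$, and for $z<0$ if $h=\infty$. Then
\begin{equation}\label{norm}
\min_{\bar c}\Big(\iint_{B_1\times(-1,0)}|\varphi_n-\bar c|^2\dz\dx
+\int_{B_1}|\varphi_n(x,0)-\bar c|^2\dx\Big)=1,
\end{equation}
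and the minimum is attained at $\bar c=0$. Moreover
$\int k^i\varphi_n(\cdot,0)\dx\to0$ for each $i$. By~\eqref{star}
and~\eqref{growth} we have, for $\rho\ge1$,
\begin{equation}\label{bounds}
\iint_{|x|<\rho}\Big(|\nabla\varphi_n|^2
+\frac{R_n^2}{h_{R_n}^2}|\partial_z\varphi_n|^2\Big)\dz\dx\le C_\eps\rho^\sigma,
\qquad\|\varphi_n(\cdot,0)\|_{L^2(B_\rho)}\le C_\eps\rho^3 .
\end{equation}
Along a subsequence, $\varphi_n$ converges to some $\varphi$, weakly in $H^1$
and strongly in $L^2$ on bounded sets, and the traces on $z=0$ converge in
$L^2_{loc}$. So $\varphi$ satisfies~\eqref{norm} and is not constant.

The trace $\varphi(\cdot,0)$ is a tempered distribution which annihilates
$\Sr_0$, hence it is a polynomial. By~\eqref{bounds} and the Poincar\'e and
trace inequalities, its squared $L^2(B_\rho)$-distance to the constants is
$O(\rho^{2+\sigma})$. For a nonconstant polynomial this quantity grows at least
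like $\rho^4$. So the trace is a constant $\bar c$.

If $h<\infty$, then $\partial_z\varphi=0$ by~\eqref{bounds}, and
$\varphi=\bar c$. If $h=\infty$, then $\varphi_n$ is harmonic for $z<-2A/R_n$,
so $\varphi$ is harmonic. The odd extension of $\varphi-\bar c$ is harmonic in
$\xR^3$, and its Dirichlet integral on a ball of radius $\rho$ is
$O(\rho^\sigma)$. By the mean value property its gradient vanishes. In both
cases we have reached a contradiction.
\end{proof}

\begin{lemm}
Let $f\in\Sr_0$ be real and let $\eps>0$. There are $C_{f,\eps}$ and
$R_{f,\eps}$ such that
\[
\int_0^T|\Psi_R(f)|^2\dt\le\eps\int_0^T\Er_R^*\dt+C_{f,\eps}R\,\Hr
\qquad\text{for all }R\ge R_{f,\eps}.
\]
\end{lemm}
\begin{proof}
In this proof the constants may depend on $f$. Fix a compact annulus
$\mathcal C\subset\xR^2\setminus\{0\}$ which contains the support of $\hat f$.
The time scale and the dispersion relation for waves of length $R$ are
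\[
\tau_R=\frac R{\sqrt{gh_R}}\le CR,\qquad
\omega_R(\xi)=\tau_R\sqrt{gG_0(\xi/R)} .
\]
If $h=\infty$ then $\omega_R=|\xi|^{1/2}$. If $h<\infty$ then
$\omega_R\to|\xi|$ in $C^\infty(\mathcal C)$ as $R\to\infty$. So, for large
$R$, the radial function $\omega_R$ is bounded in $C^\infty(\mathcal C)$, and
both $\omega_R$ and its radial derivative are bounded below on $\mathcal C$.

\smallskip
\emph{Linearization.} For $k\in\Sr_0$ with spectrum in $\mathcal C$, set
\[
u(t)[k]=\int\big(\psi\,G_0^{1/2}k_R-i\sqrt g\,\eta\,k_R\big)\dx
=\Psi_R(\omega_R(D_x)k)-i\sqrt g\int\eta\,k_R\dx .
\]
It follows from~\eqref{WW} that
$\tau_R\,\partial_tu[k]+iu[\omega_R(D_x)k]=r_1+r_2$, where
\begin{align*}
r_1&=-g^{-1/2}\int(\omega_R(D_x)k)_R\,(N-\kappa H(\eta))\dx,\\
r_2&=-i\sqrt g\,\tau_R\int\big(k_R\,G(\eta)\psi-\psi\,G_0k_R\big)\dx .
\end{align*}
Below, $C_k$ is controlled by finitely many Schwartz seminorms of $k$.
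By~\eqref{weakN} and an integration by parts in the curvature term,
$|r_1|\le C_kR^{-1}(\Er_R^*+(\Er_R^*)^{1/2})$. On the support of $F$, the
harmonic extension $\Phi$ of $k_R$ satisfies
$|\nxz\Phi|\le C_kR^{-2}(1+|x|/R)^{-4}$. So~\eqref{linG} and the
Cauchy--Schwarz inequality give
\[
|r_2|\le\frac{C_k}R\int\frac{\sqrt{|\eta|e}}{(1+|x|/R)^4}\dx
\le\frac{C_k}R\,(R\|\eta\|_{L^2})^{1/2}(\Er_R^*)^{1/2}.
\]
Since $\Er_R^*\le E_0$, we conclude that
\begin{equation}\label{source}
\big|\tau_R\,\partial_tu[k]+iu[\omega_R(D_x)k]\big|
\le C_kR^{-1/2}(\Er_R^*)^{1/2}.
\end{equation}

Let $\Lambda\ge1$, and let $I\subset[0,T]$ be an interval of length
$\Lambda\tau_R$. Put
\[
k^\theta=e^{-i\theta\omega_R(D_x)}\omega_R(D_x)^{-1}f .
\]
Since $k^0$ is real, $\Psi_R(f)$ is the real part of $u[k^0]$. Given
$t,t_0\in I$, we integrate the derivative of
$t'\mapsto u(t')[k^{(t-t')/\tau_R}]$ between $t_0$ and $t$. By~\eqref{source},
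\begin{equation}\label{Duhamel}
|\Psi_R(f)(t)|\le\big|u(t_0)[k^{(t-t_0)/\tau_R}]\big|
+\frac{C_\Lambda}{R^{1/2}}\Big(\frac1{|I|}\int_I\Er_R^*\dt'\Big)^{1/2}.
\end{equation}

\smallskip
\emph{Localization.} Fix $K\ge1$ such that $|\nabla\omega_R|\le K/4$ on
$\mathcal C$, and let $\rho=K\Lambda R$. Integrating by parts in $\xi$, we find
that
\[
|k^\theta(x)|+|\omega_R(D_x)k^\theta(x)|\le C|x|^{-5}
\qquad\text{for }|\theta|\le\Lambda,\quad|x|\ge K\Lambda/2,
\]
with $C$ independent of $\Lambda$. At time $t_0$ we split $\psi-c_\rho$ and
$\eta$ by means of the cut-off $\chi(x/\rho)$. The inner parts contribute
$\int v\,k_R^\theta\dx$ to $u(t_0)[k^\theta]$, where
\[
v=G_0^{1/2}\psi_\rho^\flat-i\sqrt g\,\chi(x/\rho)\eta,\qquad
\|v\|_{L^2}^2\le C\Er_\rho(t_0)\le C\Lambda^\sigma\Er_R^*(t_0)
\]
by~\eqref{Poinc} and~\eqref{star}. For the outer parts, \eqref{growth} and
\eqref{star} give, for $j\ge0$,
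\[
R^{-1}h_R^{1/2}\|\psi-c_\rho\|_{L^2(B_{2^j\rho})}+\|\eta\|_{L^2(B_{2^j\rho})}
\le C(2^j\Lambda)^3\,\Er_R^*(t_0)^{1/2}.
\]
On the annulus $2^{j-1}\rho\le|x|\le2^j\rho$, the functions $k_R^\theta$ and
$(\omega_R(D_x)k^\theta)_R$ have $L^2$ norm $O((2^j\Lambda)^{-4})$. Summing
over $j$, we obtain
\begin{equation}\label{local}
\Big|u(t_0)[k^\theta]-\int v\,k_R^\theta\dx\Big|
\le C\Lambda^{-1}\Er_R^*(t_0)^{1/2}\qquad\text{for }|\theta|\le\Lambda .
\end{equation}

\smallskip
\emph{Smoothing estimate.} We have
\begin{equation}\label{Kato}
\int_\xR\Big|\int v\,k_R^\theta\dx\Big|^2\dd\theta\le C\|v\|_{L^2}^2 .
\end{equation}
Indeed, the inner integral can be written as
$\int_{\mathcal C}e^{-i\theta\omega_R(\xi)}\mathsf v(\xi)\dd\xi$ with
$\|\mathsf v\|_{L^2}\le C\|v\|_{L^2}$. We pass to polar coordinates and take
$\omega_R$ as the radial variable. Then~\eqref{Kato} follows from Plancherel's
theorem in $\theta$ and the Cauchy--Schwarz inequality on the circle.

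We square~\eqref{Duhamel}, integrate over $t\in I$, and use~\eqref{local}
and~\eqref{Kato}. Since $\tau_R=|I|/\Lambda$, this yields
\[
\int_I|\Psi_R(f)|^2\dt\le C\Lambda^{\sigma-1}|I|\,\Er_R^*(t_0)
+\frac{C_\Lambda}R\int_I\Er_R^*\dt .
\]
We average over $t_0\in I$. As $\sigma<1$, by choosing first $\Lambda$ and then
$R$ large we get $\int_I|\Psi_R(f)|^2\dt\le\eps\int_I\Er_R^*\dt$. Now $[0,T]$
is a union of non-overlapping intervals of length $\Lambda\tau_R$ and of one
shorter interval. On the latter, \eqref{Psi} bounds the integral by
$C\Lambda R\Hr$.
\end{proof}

It remains to iterate. For $r_0\ge1$ to be chosen, set
\[
Z=\sup_{\rho\ge r_0}\ \rho^{-s}\int_0^T\Er_\rho\dt\le T\Hr .
\]
Since $s<\sigma$, \eqref{star} gives $\int_0^T\Er_R^*\dt\le C_1R^sZ$ for
$R\ge r_0$, with $C_1$ independent of $r_0$. We choose $\delta$, then $\eps$,
then $r_0$, so that
\[
C_0C_1\delta^{\sigma-s}\le\frac14,\qquad
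C_\delta C_1\eps\,\delta^{-s}\le\frac14,\qquad
r_0\ge\max\{R_\delta,R_\eps\}.
\]
Propositions~\ref{P:scale} and~\ref{P:long}, applied with $R=\rho/\delta$, show
that
\[
\rho^{-s}\int_0^T\Er_\rho\dt\le\frac Z2+C\rho^{1-s}\Pm_\rho
\qquad\text{for all }\rho\ge r_0 .
\]
Let $\rho_1>0$. We use this inequality when $\rho\le\rho_1$, and the bound
$\Er_\rho\le\Hr$ when $\rho>\rho_1$. It follows that
\[
Z\le C\rho_1^{1-s}\min\{\Pm,\rho_1^{1/2}\}+2\rho_1^{-s}T\Hr .
\]
The choices $\rho_1=T$ and $\rho_1=T^{2/3}$ give $Z\le CT^{1-s}\Pm$ and
$Z\le CT^{1-2s/3}$. This proves Theorem~\ref{T3} for $r\ge r_0$. The case
$1\le r\le r_0$ follows from $\Er_r\le\Er_{r_0}$.

\appendix

\section{Proof of Lemma~\ref{L:Rellich}}\label{A:Rellich}

We extend the computation made in the appendix of~\cite{Stab}, which treats
$d=1$ and $\mu=\mu(x)$. Since $\phi$ is harmonic, the symmetric tensor
\[
\mathbb T=\nxy\phi\otimes\nxy\phi-\tfrac12|\nxy\phi|^2\,\mathrm{Id}
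\]
is divergence free. For a Lipschitz vector field $X$, compactly supported in
$x$, we thus have
\[
\int(\mathbb TX)|_{y=\eta}\cdot(-\nabla\eta,1)\dx
=\iint_{\Omega_\ell}\mathbb T:\nxy X\dy\dx
+\int(\mathbb TX)|_{y=-\ell}\cdot(0,1)\dx .
\]
Take $X=(m,\mu)$. Since $\nabla\psi=(\nabla\phi+\phi_y\nabla\eta)|_{y=\eta}$,
the integrand on the left is
\[
G(\eta)\psi\,m\cdot\nabla\psi+N\,(m\cdot\nabla\eta-\mu|_{y=\eta}).
\]
The cases $\mu=0$ and $m=0$ are~\eqref{R1} and~\eqref{R2}.

In~\eqref{weakN} we may assume, by truncation, that $k$ has compact support.
To bound the first term, we apply~\eqref{R2} with
$\mu=k(x)(1+(y-\eta)/\tau)_+$ and $\tau=\min\{1,h/2\}$, noting that $\mu$
vanishes on $y=-\ell$. The bound on the second term then follows
from~\eqref{R2} with $\mu=k(x)$.

\section{Proof of Lemma~\ref{L:flat}}\label{A:flat}

$i)$ Let $\varsigma$ be the last component of $\Sigma$. It is continuous, and
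equal to $z$ outside the layer $\{-b(x)<z<0\}$. In the layer,
\[
\partial_z\varsigma=1+\frac\eta b,\qquad
\nabla\varsigma=\Big(1+\frac zb\Big)\nabla\eta-\frac{\eta z}{b^2}\nabla b .
\]
Since $-h/2\le\eta\le A$, we have $-1/2\le\eta/b\le C$. Also $|\nabla b|\le2$.
So $\Sigma$ is bi-Lipschitz. It preserves vertical lines, which gives the bound
on $\nxz\tphi$. The bound on $G_0^{1/2}\psi$ is Dirichlet's principle:
$\|G_0^{1/2}\psi\|_{L^2}^2$ is the least Dirichlet integral among the
extensions of $\psi$ to $S$.

$ii)$ Let $\Phi$ be Lipschitz with compact support in $\overline S$. We apply
Green's formula in $\Omega$ with the test function $\Phi\circ\Sigma^{-1}$, and
change variables. We get
\[
\int\Phi|_{z=0}\,G(\eta)\psi\dx=\iint_S(\nxz\tphi+F)\cdot\nxz\Phi\dz\dx,
\]
where
\[
F=\big(\det(D\Sigma)(D\Sigma)^{-1}(D\Sigma)^{-\top}-\mathrm{Id}\big)\nxz\tphi .
\]
This gives the equation for $\tphi$. The field $F$ is $O(|\nxz\tphi|)$, and it
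vanishes outside the layer, whose thickness is at most $2|\eta|$. The bound on
$\int|F|\dz$ follows by the Cauchy--Schwarz inequality. Now let $\Phi$ be the
harmonic extension of $k$. If $k\in\Sr_0$ it decays rapidly. If $k$ is a
Poisson kernel, then $\Phi=O(|(x,z)|^{-1})$ and $\nxz\Phi=O(|(x,z)|^{-2})$. As
$\nxz\tphi\in L^2(S)$, a truncation shows that the identity above holds for
this $\Phi$, and also that $\iint_S\nxz\tphi\cdot\nxz\Phi=\int\psi\,G_0k$.
This proves~\eqref{linG}.

$iii)$ The set $S_R$ is convex with diameter at most $3R$, and
\[
h_R|\psi-\bar c|^2\le2\int_{-h_R}^0|\tphi-\bar c|^2\dz
+2h_R^2\int_{-h_R}^0|\partial_z\tphi|^2\dz .
\]
So $\Lr_R\le C\Er_R$ by Poincar\'e's inequality. To bound
$G_0^{1/2}\psi_R^\flat$, we apply Dirichlet's principle to the extension
$\chi(x/R)(\tphi-c_R)$, multiplied by $(1+z/R)_+$ if $h=\infty$. This
proves~\eqref{Poinc}. In particular
$\|\psi-c_\rho\|_{L^2(B_\rho)}\le C\rho\,h_\rho^{-1/2}\Er_\rho^{1/2}$, and the
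same holds with $R$ in place of $\rho$. Since $h_R\le h_\rho$, $d\le2$ and
\[
|B_R|^{1/2}|c_\rho-c_R|\le\|\psi-c_R\|_{L^2(B_R)}+\|\psi-c_\rho\|_{L^2(B_\rho)},
\]
we obtain~\eqref{growth}.

$iv)$ On the support of $m$ we have $\nabla\psi=\nabla\psi_R^\flat$. Since
$|\xi|^2\le C(1+|\xi|)G_0(\xi)$, it follows from~\eqref{Poinc} that
\[
\Big|\int\eta\,m\cdot\nabla\psi\dx\Big|\le C\Hr^{1/2}\|m\eta\|_{H^{1/2}} .
\]
The last norm is at most $C\|m\|_{W^{1,\infty}}\|\eta\|_{H^{1/2}}$. It is also
at most
\[
\|m\eta\|_{L^2}^{1/2}\|m\eta\|_{H^1}^{1/2}\le C\|m\|_{W^{1,\infty}}R^{d/4},
\]
because $|\nabla\eta|\le1$. This proves~\eqref{mom}.

\end{document}
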